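\documentclass[11pt]{article}

\usepackage{amsmath,amsfonts,amsthm,amssymb,url,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{qtn}[thm]{Question}

\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\bbB}{\mathbb{B}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\frH}{\mathfrak{H}}
\newcommand{\Gam}{\Gamma}
\newcommand{\Del}{\Delta}
\newcommand{\Lam}{\Lambda}
\newcommand{\bs}{\backslash}
\newcommand{\lra}{\longrightarrow}
\newcommand{\ssm}{\smallsetminus}
\newcommand{\wt}{\widetilde}

\DeclareMathOperator{\Ann}{Ann}
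\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\U}{U}

\newenvironment{pf}{\begin{proof}}{\end{proof}}

\title{Complete rational curves in moduli spaces of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
This paper shows that the coarse moduli space $M_g$ of smooth complex curves of genus $g$ contains a complete rational curve for every $g \ge 3$. This determines the smallest genus of a complete curve in $M_g$ whenever such a curve exists. For $M_3$ the best previous construction, due to Grushevsky and Ritzenthaler, has genus five. The curves for odd $g$ come from a quotient of the disk by an arithmetic triangle group, and those for even $g$ come from cyclic covers of a curve of genus two. The first construction also produces a compact Shimura curve lying entirely in $M_3$, along with Kodaira fibrations of every odd fiber genus over a base of genus at most $21$. Finally, $M_g$ is shown to contain a complete rational surface for infinitely many $g$.
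\end{abstract}

\section{Introduction}\label{sec:Intro}

Let $M_g$ be the coarse moduli space of smooth complex projective curves of genus $g$. It is affine for $g \le 2$. For $g \ge 3$ it contains complete curves, since the boundary of its Satake compactification has codimension two, and by a theorem of Diaz it contains no complete subvariety of dimension greater than $g-2$ \cite{Diaz}. Curves cut out by general hyperplanes have very large genus, and the search for simpler ones has a long history; see for example \cite{Kodaira, GDH, Zaal, Oort, ZaalThesis} and \cite[Ch.\ 2]{HarrisMorrison}. This paper concerns the following question, where genus means geometric genus.

\begin{qtn}\label{qtn:Main}
Given $g \ge 3$, what is the smallest genus of a complete curve in $M_g$? In particular, for which $g$ does $M_g$ contain a complete rational curve?
\end{qtn}

The base of a non-isotrivial family of smooth curves over a complete curve has genus at least two. However, a curve in the coarse space need not carry a family, and Oort showed that complete rational curves do occur for some values of $g$ \cite{Oort}. The case $g = 3$ has been the most resistant, because the usual constructions by branched covers of a curve of genus at least two are unavailable there. The first explicit complete curves in $M_3$ were found by Zaal \cite{Zaal}. Very recently, Grushevsky and Ritzenthaler constructed one of genus five, as well as one of genus $19$ through a general point \cite{GR}. This paper answers Question \ref{qtn:Main} for all $g$.

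\begin{thm}\label{thm:Main}
For every $g \ge 3$ there is a nonconstant morphism $\bbP^1 \to M_g$. In other words, $M_g$ contains a complete rational curve.
\end{thm}

Theorem \ref{thm:Main} can be rephrased in terms of curves over function fields.

\begin{cor}\label{cor:Main}
Given $g \ge 1$, there is a non-isotrivial curve of genus $g$ over $\bbC(t)$ with potentially good reduction at every place if and only if $g \ge 3$.
\end{cor}

The proof of Theorem \ref{thm:Main} rests on two examples. The first, constructed in \S\ref{sec:Ex1}, is a family of principally polarized abelian threefolds over the disk $\bbB^1$. Each is obtained by gluing a fixed elliptic curve to an abelian surface with a polarization of type $(1,6)$, in the manner of Frey and Kani \cite{FreyKani}. The point is to choose the surfaces so that \emph{none} of the threefolds is a product, and hence all are Jacobians of smooth curves. It is shown in \S\ref{sec:Rational} that the family is invariant under a subgroup of index six in the $(3,4,4)$ triangle group, and that the quotient of $\bbB^1$ by this subgroup is $\bbP^1$. This settles $g = 3$, and \'etale covers pulled back from the fixed elliptic curve then give every odd genus.

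The second example, in \S\ref{sec:Ex2}, gives every even genus. The families used there are due to Gonz\'alez-D\'iez and Harvey \cite{GDH} and to Bryan and Donagi \cite{BryanDonagi}. All that is added here is the observation that their moduli maps factor through the quotient of an elliptic curve by an involution with fixed points.

The first example has some further consequences. Let $A_3$ be the moduli space of principally polarized abelian threefolds, which contains $M_3$ as an open subset.

\begin{thm}\label{thm:Shimura}
There is a compact Shimura curve of genus zero in $A_3$ that is entirely contained in $M_3$.
\end{thm}

Recall that a \emph{Kodaira fibration} is a non-isotrivial smooth family of projective curves over a smooth projective curve. Catanese asked for the smallest base genus $b(g)$ of a Kodaira fibration with fibers of genus $g$ \cite[\S 1.2]{Catanese}. For even $g$ the construction in \cite{BryanDonagi} gives $b(g) \le g^2/2 + 1$. For odd $g$, \S\ref{sec:Kodaira} proves an absolute bound.

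\begin{thm}\label{thm:Kodaira}
For every odd $g \ge 3$ there is a Kodaira fibration with fibers of genus $g$ over a curve of genus at most $21$. For $g = 3$ it can be chosen so that its connected monodromy group is a form of $\SL_2$.
\end{thm}

Kodaira fibrations of genus three with a constant elliptic factor were previously obtained by Flapan, with monodromy group $\Sp_4$ \cite{Flapan}. The group $\SL_2$ is missing from the list of possible monodromy groups in that paper; see Remark \ref{rem:Flapan} for the reason.

\medskip

One can also ask for complete rational subvarieties of higher dimension. The following is proved in \S\ref{sec:Surface} by dividing the square of a curve of genus two by a group of order five.

\begin{thm}\label{thm:Surface}
For infinitely many $g$, the space $M_g$ contains a complete rational surface.
\end{thm}

The rational curves in $M_3$ found here parametrize curves with nonsimple Jacobian, whereas the curve of genus five in \cite{GR} is Hodge-generic. Thus the methods of this paper leave the following open.

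\begin{qtn}\label{qtn:Generic}
Does $M_3$ contain a Hodge-generic complete rational curve? Does some $M_g$ contain a complete rational threefold?
\end{qtn}

\section{Maps to the coarse moduli space}\label{sec:Prelim}

All varieties are over $\bbC$. By Chow's theorem, a holomorphic map from a projective variety to $M_g$ is a morphism. The maps in this paper are shown to be nonconstant using the following classical theorem; see \cite{Kani}.

\begin{thm}[de Franchis--Severi]\label{thm:dF}
A smooth projective curve admits nonconstant maps to only finitely many isomorphism classes of smooth projective curves of genus at least two, and it admits only finitely many nonconstant maps to each.
\end{thm}

The next lemma is used to descend maps to a quotient.

\begin{lem}\label{lem:Descent}
Let $\nu : W \to Z$ be a finite surjective morphism of irreducible projective varieties with $Z$ normal. If a morphism $\mu : W \to M_g$ is constant on each fiber of $\nu$, then $\mu$ factors through a morphism $Z \to M_g$.
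\end{lem}

\begin{pf}
The image of $(\nu, \mu)$ in $Z \times M_g$ is a projective variety mapping bijectively to $Z$. This map is finite and, in characteristic zero, birational. It is therefore an isomorphism by normality of $Z$.
\end{pf}

Now let $L$ be a lattice of rank six with a unimodular alternating form $\omega$. The Siegel space $\frH$ consists of the complex structures $J$ on $L \otimes \bbR$ that preserve $\omega$ and satisfy $\omega(Jx, x) > 0$ for $x \neq 0$. Each point of $\frH$ determines a principally polarized abelian threefold. Let $\frH^\circ$ be the open subset where this threefold is \emph{indecomposable}, that is, not a product of principally polarized abelian varieties of smaller dimension.

Let $\calT$ be the Torelli space of curves $F$ of genus three with a symplectic isomorphism $H_1(F, \bbZ) \cong L$. This is a complex manifold carrying a universal curve, and $\Sp(L)$ acts compatibly on both. The following combines the Torelli theorem \cite[\S 11.1]{BL} with a theorem of Oort and Ueno \cite{OortUeno}.

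\begin{thm}\label{thm:Torelli}
The period map $\calT \to \frH$ has image $\frH^\circ$, and its fibers are the orbits of $-1 \in \Sp(L)$. The fixed points of $-1$ on $\calT$ are exactly the hyperelliptic curves.
\end{thm}

In particular $\calT / \{\pm 1\} \to \frH^\circ$ is a holomorphic bijection from a normal complex space to a manifold, so it is biholomorphic. A subgroup $K \le L$ of index $m$ determines a connected abelian \'etale cover $F_K \to F$ of degree $m$ for each point of $\calT$, and $F_K$ has genus $2m+1$.

\begin{lem}\label{lem:Covers}
There is a holomorphic map $\mu_K : \frH^\circ \to M_{2m+1}$ that sends the period point of $F$ to $F_K$. It is invariant under the stabilizer of $K$ in $\Sp(L)$, and its fibers are countable.
\end{lem}

\begin{pf}
The universal curve is topologically trivial over small balls in $\calT$, so the covers $F_K$ locally form holomorphic families. The resulting holomorphic map $\calT \to M_{2m+1}$ is invariant under the stabilizer of $K$. That group contains $-1$, hence the map descends to $\frH^\circ$. By Theorem \ref{thm:dF}, the curve $F_K$ determines $F$ up to finitely many choices, and each $F$ has countably many markings.
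\end{pf}

\section{The first example}\label{sec:Ex1}

Let $\Lam$ be the free $\bbZ[i]$-module with basis $e, f$, and let $h$ be the hermitian form on $V = \Lam \otimes_\bbZ \bbR \cong \bbC^2$, linear in the first variable, with
\begin{equation}\label{eq:Form}
h(e,e) = 2, \qquad h(f,f) = -2, \qquad h(e,f) = 1+i.
\end{equation}
The Gram determinant is $-6$, so $h$ has signature $(1,1)$. All values of $h$ on $\Lam \times \Lam$ lie in $(1+i)\bbZ[i]$, and hence $h(x,x)$ is even for $x \in \Lam$. In the orthogonal basis $e$, $f - \frac{1-i}{2} e$ the form is $2|a|^2 - 3|b|^2$. Since $3/2$ is not a norm from $\bbQ(i)$, it follows that
\begin{equation}\label{eq:Even}
h(x,x) \in 2\bbZ \ssm \{0\} \qquad \textrm{for all nonzero } x \in \Lam.
\end{equation}

Set $\omega = \Ima h$, which is an integral alternating form on $\Lam$. Its dual lattice is
\[
\Lam^\sharp = \left\{ x \in V\ :\ h(x, \Lam) \subseteq \bbZ[i] \right\}\!,
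\]
and this contains $\Lam$ with index $36$. The elementary divisors of $\omega$ therefore have product $6$, so they are $(1,6)$ and $\Lam^\sharp / \Lam \cong (\bbZ/6)^2$.

Let $\bbB^1$ be the disk of $h$-negative complex lines in $V$. For $\xi \in \bbB^1$, let $J_\xi$ be the linear map acting by $i$ on $\xi^\perp$ and by $-i$ on $\xi$. Then $J_\xi^2 = -1$ and $J_\xi$ preserves $h$. If $x = x_+ + x_-$ is nonzero with $x_+ \in \xi^\perp$ and $x_- \in \xi$, then
\[
\omega(J_\xi x, x) = h(x_+, x_+) - h(x_-, x_-) > 0.
\]
Thus $A_\xi = (V, J_\xi) / \Lam$ is an abelian surface with a polarization of type $(1,6)$. Using $h$ to identify $V \otimes_\bbR \bbC$ with $V \oplus V^*$, the $(-i)$-eigenspace of $J_\xi$ is
\begin{equation}\label{eq:Hodge}
\xi \oplus \Ann(\xi) \subset V \oplus V^*,
\end{equation}
so $A_\xi$ varies holomorphically with $\xi$.

The \emph{degree} of an elliptic curve in a polarized abelian variety will mean the degree of the induced polarization. The following lemma is the reason for the choice of $h$.

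\begin{lem}\label{lem:Key}
Let $\xi \in \bbB^1$ and let $E^\prime \subset A_\xi$ be an elliptic curve. Then:
\begin{enumerate}
\item[(i)] $E^\prime$ has degree at least two;
\item[(ii)] $E^\prime$ has complex multiplication, by a field other than $\bbQ(\sqrt{-2})$.
\end{enumerate}
\end{lem}

\begin{pf}
Write $E^\prime = W / (\bbZ u \oplus \bbZ v)$, where $W \subset V$ is a real plane stable under $J_\xi$ and $\bbZ u \oplus \bbZ v = W \cap \Lam$. The degree of $E^\prime$ is $d = |\omega(u,v)| > 0$. Let $\delta \in \bbZ[i]$ be the determinant of $(u,v)$ with respect to the basis $e, f$. Comparing Gram determinants gives
\[
h(u,u) h(v,v) - |h(u,v)|^2 = -6 |\delta|^2.
\]
Consider the symmetric form $q = \Rea h$ on $W$. It is invariant under $J_\xi$, so $q(u, J_\xi u) = 0$ and $q(J_\xi u, J_\xi u) = q(u,u)$. Since $q(u,u) \neq 0$ by \eqref{eq:Even}, the form $q$ is definite. Its determinant in the basis $u,v$ is then positive:
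\begin{equation}\label{eq:Det}
0 < h(u,u) h(v,v) - \left(\Rea h(u,v)\right)^2 = d^2 - 6 |\delta|^2.
\end{equation}

If $\delta \neq 0$, then \eqref{eq:Det} gives $d \ge 3$. If $\delta = 0$, then $u$ and $v$ span a complex line, so $W \cap \Lam = \bbZ[i] w$ for some $w$. In that case $d = |\omega(iw, w)| = |h(w,w)|$, which is at least two by \eqref{eq:Even}. This proves (i).

The complex structure on $W$ is rotation through a right angle for the definite integral form $q$. Thus $E^\prime$ has complex multiplication by the field $\bbQ\big(\sqrt{6|\delta|^2 - d^2}\big)$. If this field were $\bbQ(\sqrt{-2})$, there would be $k \in \bbQ$ with
\[
d^2 - 2 k^2 = 6 |\delta|^2.
\]
The prime $3$ is inert in both $\bbQ(\sqrt{2})$ and $\bbQ(i)$. Hence the left side is nonzero with even $3$-adic valuation, while the right side is zero or has odd $3$-adic valuation. This contradiction proves (ii).
\end{pf}

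Now fix an elliptic curve $E$ that either has no complex multiplication or has complex multiplication by $\bbQ(\sqrt{-2})$. Write $E = (\Sigma \otimes \bbR) / \Sigma$ with $\Sigma \cong \bbZ^2$, and give $\Sigma$ the alternating form $\omega_E$ that is six times the principal polarization. Its dual lattice is $\Sigma^\sharp = \frac{1}{6} \Sigma$.

Each of $\Lam^\sharp / \Lam$ and $\Sigma^\sharp / \Sigma$ is isomorphic to $(\bbZ/6)^2$ and carries a nondegenerate alternating pairing with values in $\frac{1}{6}\bbZ / \bbZ$. Such a pairing is unique up to isomorphism, so there is an isomorphism $\alpha : \Lam^\sharp / \Lam \to \Sigma^\sharp / \Sigma$ that reverses the sign of the pairing. Define
\begin{equation}\label{eq:Glue}
L = \left\{ (x,y) \in \Lam^\sharp \oplus \Sigma^\sharp\ :\ \alpha(x + \Lam) = y + \Sigma \right\}\!.
\end{equation}
The form $\omega \oplus \omega_E$ is integral on $L$. It has determinant $36^2$ on the sublattice $\Lam \oplus \Sigma$, which has index $36$, so it is unimodular on $L$. Combining $J_\xi$ with the complex structure of $E$ therefore defines an injective holomorphic map
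\[
\Pi : \bbB^1 \lra \frH
\]
to the Siegel space of $L$. Let $P_\xi$ be the principally polarized abelian threefold associated with $\Pi(\xi)$. Since $L \cap V = \Lam$ and $L \cap (\Sigma \otimes \bbR) = \Sigma$, both $A_\xi$ and $E$ are abelian subvarieties of $P_\xi$, and the induced polarizations are $\omega$ and $\omega_E$.

\begin{prop}\label{prop:Indec}
The threefold $P_\xi$ is indecomposable for every $\xi \in \bbB^1$. That is, $\Pi(\bbB^1) \subset \frH^\circ$.
\end{prop}

\begin{pf}
A decomposable threefold has a factor of dimension one, so it contains an elliptic curve $E^\prime$ of degree one. Suppose that $P_\xi$ contains such a curve. The quotients $P_\xi / A_\xi$ and $P_\xi / E$ are isogenous to $E$ and $A_\xi$, respectively. If $E^\prime$ had nonzero image in both, then $E$ would be isogenous to an elliptic curve in $A_\xi$, which is impossible by Lemma \ref{lem:Key}(ii) and the choice of $E$. Hence either $E^\prime = E$ or $E^\prime \subset A_\xi$. The curve $E$ has degree six, and elliptic curves in $A_\xi$ have degree at least two by Lemma \ref{lem:Key}(i), so both cases are impossible.
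\end{pf}

\section{Rationality of the example in \S\ref{sec:Ex1}}\label{sec:Rational}

Retain the notation of \S\ref{sec:Ex1}, and let $\U(\Lam)$ be the group of $\bbZ[i]$-linear isometries of $\Lam$. Every $\gamma \in \U(\Lam)$ satisfies $J_{\gamma \xi} = \gamma J_\xi \gamma^{-1}$. If $\gamma$ also acts trivially on $\Lam^\sharp / \Lam$, then $\gamma \oplus 1$ preserves the lattice $L$ in \eqref{eq:Glue} and
\begin{equation}\label{eq:Equivariant}
\Pi(\gamma \xi) = (\gamma \oplus 1)\, \Pi(\xi).
\end{equation}
The goal of this section is to find enough such elements for the quotient of $\bbB^1$ to be $\bbP^1$.

For $v \in \Lam$ with $h(v,v) = \pm 2$, consider the complex reflections
\begin{align*}
s_v(x) &= x + (i-1) \frac{h(x,v)}{h(v,v)}\, v, &
r_v(x) &= s_v^2(x) = x \mp h(x,v)\, v
\end{align*}
of order four and two. Both lie in $\U(\Lam)$, since $h(\Lam, v) \subseteq (1+i)\bbZ[i]$. The formula for $r_v$ shows that $r_v(x) - x \in \Lam$ for all $x \in \Lam^\sharp$, so $r_v$ acts trivially on $\Lam^\sharp / \Lam$.

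Let $\Gam$ be the group generated by $s_e$ and $s_f$, and let $\Gam_0$ be the normal closure of $r_e$ and $r_f$ in $\Gam$. All conjugates of $r_e$ and $r_f$ are of the form $r_v$, hence \eqref{eq:Equivariant} holds for every $\gamma \in \Gam_0$.

\begin{lem}\label{lem:Triangle}
The group $\Gam_0$ acts faithfully on $\bbB^1$ as a cocompact Fuchsian group. The quotient $\Gam_0 \bs \bbB^1$ is $\bbP^1$ with six cone points of order two, and the elements of $\Gam_0$ of finite order other than the identity are reflections $r_v$.
\end{lem}

\begin{pf}
In the basis $e, f$ one has
\[
s_e = \begin{pmatrix} i & i \\ 0 & 1 \end{pmatrix}\!, \qquad
s_f = \begin{pmatrix} 1 & 0 \\ 1 & i \end{pmatrix}\!, \qquad
s_e s_f^{-1} = \begin{pmatrix} i-1 & 1 \\ i & -i \end{pmatrix}\!.
\]
The last matrix has trace $-1$ and determinant $1$, so it has order three. Let $a$ and $b$ be the isometries of $\bbB^1$ induced by $s_e$ and $s_f^{-1}$. They are rotations of order four about the points $e^\perp$ and $\bbC f$, which are distinct because $h(e,f) \neq 0$, and $ab$ is a rotation of order three.

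The centers of $a$, $b$, and $ab$ are then the vertices of a hyperbolic triangle, and each rotation is through twice the interior angle, up to sign. Two of the interior angles therefore lie in $\{\pi/4, 3\pi/4\}$, and the third lies in $\{\pi/3, 2\pi/3\}$. The angle sum is less than $\pi$, so the angles are $\pi/4$, $\pi/4$, and $\pi/3$. By Poincar\'e's polygon theorem, the image of $\Gam$ in $\Aut(\bbB^1)$ is the cocompact triangle group
\[
\Del = \left\langle a, b\ |\ a^4, b^4, (ab)^3 \right\rangle\!.
\]

The image $\Del_0$ of $\Gam_0$ is the normal closure of $a^2$ and $b^2$, and so
\[
\Del / \Del_0 = \left\langle a, b\ |\ a^2, b^2, (ab)^3 \right\rangle \cong S_3.
\]
Thus $\Del_0 \bs \bbB^1$ is an $S_3$-cover of $\Del \bs \bbB^1 \cong \bbP^1$ branched over three points with indices $2, 2, 3$. Its Euler characteristic is $12 - 3 - 3 - 4 = 2$, so it is $\bbP^1$. Its cone points are the six points above the two cone points of order four, and their stabilizers are generated by conjugates of $a^2$ and $b^2$.

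Finally, the kernel of $\Gam_0 \to \Del_0$ consists of scalars in $\{\pm 1, \pm i\}$ acting trivially on $\Lam^\sharp / \Lam$. That group has elements of order three, and these are moved by $-1$ and hence by $\pm i$. The kernel is therefore trivial.
\end{pf}

\begin{rem}
The group $\Del$ appears on Takeuchi's list of arithmetic triangle groups \cite{Takeuchi}, and its quaternion algebra is the one over $\bbQ$ with discriminant $6$. The surfaces $A_\xi$ have multiplication by this algebra. Neither fact is needed here.
\end{rem}

The projection $L \to \Sigma^\sharp$ is surjective and invariant under $\Gam_0$. Composing it with a surjection $\Sigma^\sharp \to \bbZ$ gives a $\Gam_0$-invariant surjection
\begin{equation}\label{eq:Class}
\theta : L \lra \bbZ.
\end{equation}

\begin{prop}\label{prop:Odd}
For every $m \ge 1$ there is a nonconstant morphism $\bbP^1 \to M_{2m+1}$.
\end{prop}

\begin{pf}
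The subgroup $K = \theta^{-1}(m \bbZ)$ has index $m$ in $L$ and is stable under $\Gam_0$. By Proposition \ref{prop:Indec} and Lemma \ref{lem:Covers}, there is a holomorphic map
\[
\mu_K \circ \Pi : \bbB^1 \lra M_{2m+1},
\]
and it is $\Gam_0$-invariant by \eqref{eq:Equivariant}. It is nonconstant because $\Pi$ is injective and $\mu_K$ has countable fibers. By Lemma \ref{lem:Triangle} it descends to $\Gam_0 \bs \bbB^1 \cong \bbP^1$.
\end{pf}

\begin{pf}[Proof of Theorem \ref{thm:Shimura}]
Take $E$ with complex multiplication by $\bbQ(\sqrt{-2})$, and let $Z$ be the image of $\bbB^1$ in $A_3$. It is a complete rational curve by Lemma \ref{lem:Triangle}, and it lies in $M_3$ by Proposition \ref{prop:Indec} and Theorem \ref{thm:Torelli}. The disk $\Pi(\bbB^1)$ is the symmetric space of the subgroup $\SU(h)$ of $\Sp(L \otimes \bbR)$, so $Z$ is totally geodesic. For $\xi = \bbC f$ the threefold $P_\xi$ is isogenous to $(\bbC / \bbZ[i])^2 \times E$, so $Z$ contains a CM point. A totally geodesic subvariety of $A_3$ containing a CM point is a Shimura subvariety \cite[Thm.\ 4.3]{Moonen}.
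\end{pf}

\section{Kodaira fibrations from the example in \S\ref{sec:Ex1}}\label{sec:Kodaira}

Let $\Gam_1$ be the subgroup of $\Gam_0$ consisting of elements with determinant one. Every $r_v$ has determinant $-1$, so Lemma \ref{lem:Triangle} implies that $\Gam_1$ is torsion-free of index two. Then $S = \Gam_1 \bs \bbB^1$ is a double cover of $\bbP^1$ branched over six points, hence a curve of genus two. Each point of $S$ determines a smooth curve of genus three. The only obstruction to assembling these into a family comes from the hyperelliptic ones, so the first task is to count them.

\begin{lem}\label{lem:Hyp}
At most $36$ points of $S$ correspond to hyperelliptic curves.
\end{lem}

\begin{pf}
By \eqref{eq:Hodge}, the tangent space to $A_\xi$ at the origin is $(V/\xi) \oplus \xi^*$. Its determinant is $\Hom(\xi, V/\xi)$, the tangent space to $\bbB^1$ at $\xi$. This identification is equivariant, and $\Gam_1$ acts trivially on $E$. The determinant of the Hodge bundle of the family $P_\xi$ thus descends to the canonical bundle $K_S$, which has degree two.

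The product $\chi_{18}$ of the even theta constants is a Siegel modular form of weight $18$ that vanishes at a Jacobian exactly when the curve is hyperelliptic \cite{Igusa}. It pulls back to a section of $K_S^{\otimes 18}$. This section is not identically zero, since the hyperelliptic locus in $M_3$ is affine and so contains no complete curve. It therefore has at most $36$ zeros.
\end{pf}

\begin{pf}[Proof of Theorem \ref{thm:Kodaira}]
Let $\wt{\bbB}$ be the normalization of $\bbB^1 \times_{\frH^\circ} \calT$. By Theorem \ref{thm:Torelli} and Lemma \ref{lem:Hyp}, this is a double cover of $\bbB^1$ that is unramified away from the hyperelliptic points. The group $\Gam_1$, considered as a subgroup of $\Sp(L)$, acts freely on $\wt{\bbB}$ and compatibly on the pullback of the universal curve. Let $B$ be a connected component of $\Gam_1 \bs \wt{\bbB}$. The quotient family $Y \to B$ is a Kodaira fibration with fibers of genus three. The map $B \to S$ has degree at most two and at most $36$ branch points, hence
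\[
2 g(B) - 2 \le 2 \cdot 2 + 36
\]
and $g(B) \le 21$. The monodromy group on the homology of the fiber has finite index in $\Gam_1$, so its Zariski closure is $\SU(h)$ by the Borel density theorem. This is a form of $\SL_2$, which completes the case $g = 3$.

The homomorphism $\theta$ in \eqref{eq:Class} is a monodromy invariant class in $H^1(F, \bbZ)$, where $F$ is a fiber. The class of $F$ has infinite order in $H^2(Y, \bbZ)$, since $K_Y \cdot F = 4$. Thus $H^2(B, \bbZ) \to H^2(Y, \bbZ)$ is injective, and the Leray spectral sequence shows that $\theta$ extends to a class in $H^1(Y, \bbZ)$. Its reduction modulo $m$ defines a cyclic \'etale cover $Y_m \to Y$ of degree $m$. Since $\theta$ is surjective, the fibers of $Y_m \to B$ are connected of genus $2m+1$, and the family is not isotrivial by Theorem \ref{thm:dF}.
\end{pf}

\begin{rem}\label{rem:Flapan}
The arXiv version of \cite{Flapan} excludes Kodaira fibrations whose only varying factor is an abelian surface with quaternionic multiplication. The argument there, in \S 4.1, quotes a theorem that a compact submanifold of $M_g$ that is totally geodesic in $A_g$ must be a ball quotient, and then rules out quotients of the upper half-plane. However, the upper half-plane is the ball of dimension one, so there is no contradiction. Theorem \ref{thm:Kodaira} shows that this case occurs. Note also that the base change $B \to S$ is allowed to ramify, so the theorem does not conflict with results such as those in \cite{Moller} on smooth families over a Shimura curve itself.
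\end{rem}

\section{The second example}\label{sec:Ex2}

Fix $n \ge 2$. Let $C$ be the curve of genus two with equation $y^2 = x^6 + 1$. Write $\sigma(x,y) = (x,-y)$ for its hyperelliptic involution, and set $\tau(x,y) = (-x,y)$. The quotient map $\pi : C \to C/\tau$ is a double cover of an elliptic curve.

Suppose that $p \neq q$ are points of $C$ and $\calL \in \Pic^0(C)$ satisfies $\calL^n \cong \calO(p-q)$. Choose a divisor $D$ representing $\calL$ and a rational function $\phi$ with divisor $p - q - nD$. Let $F(p,q,\calL)$ be the smooth projective model of $z^n = \phi$, which does not depend on these choices. It is a cyclic cover of $C$ that is totally ramified over $p$ and $q$ and unramified elsewhere. It is therefore connected, and it has genus $2n$ by the Riemann--Hurwitz formula.

\begin{lem}\label{lem:Unique}
If $\calL \in \Pic^0(C)$ and $\calL^n$ is nontrivial, then there are either one or two pairs $(p,q)$ with $\calL^n \cong \calO(p-q)$. The isomorphism class $F_\calL$ of $F(p,q,\calL)$ is independent of the pair, and $F_{\tau^* \calL} = F_\calL$.
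\end{lem}

\begin{pf}
Since $q + \sigma q$ is a canonical divisor, $\calL^n \cong \calO(p-q)$ if and only if $p + \sigma q$ lies in $|K_C \otimes \calL^n|$. By Riemann--Roch this linear system consists of exactly one divisor. Thus a solution $(p,q)$ exists, and the only other possible solution is $(\sigma q, \sigma p)$. Now
\[
F(p, q, \calL) \cong F(\sigma p, \sigma q, \calL^{-1}) \cong F(\sigma q, \sigma p, \calL).
\]
The first isomorphism is pullback by $\sigma$, which acts on $\Pic^0(C)$ by $-1$, and the second replaces $z$ with $1/z$. Similarly, pullback by $\tau$ identifies $F(p,q,\calL)$ with $F(\tau p, \tau q, \tau^* \calL)$.
\end{pf}

Let $Q$ be the identity component of the kernel of the norm map
\[
\Nm : \Pic^0(C) \lra \Pic^0(C/\tau).
\]
Then $Q$ is an elliptic curve on which $\tau^*$ acts by $-1$. Choose a point $\epsilon_0$ of infinite order in $\Pic^0(C/\tau)$, and consider the coset
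\[
T = \pi^* \epsilon_0 + Q \subset \Pic^0(C).
\]
Every $\calL \in T$ has norm $2 \epsilon_0$, so $\calL^n$ is nontrivial. Since $\tau^*$ fixes $\pi^* \epsilon_0$, it preserves $T$, and $T / \tau^* \cong Q / \{\pm 1\} \cong \bbP^1$.

\begin{prop}\label{prop:Even}
The assignment $\calL \mapsto F_\calL$ induces a nonconstant morphism $T / \tau^* \to M_{2n}$.
\end{prop}

\begin{pf}
By Lemma \ref{lem:Unique}, the variety
\[
\left\{ (p,q,\calL) \in C \times C \times T\ :\ \calL^n \cong \calO(p-q) \right\}
\]
is finite and surjective over $T$. Let $B$ be the normalization of a component that dominates $T$. The graphs $D_p, D_q \subset B \times C$ of the two maps $B \to C$ are disjoint, because $\calL^n$ is never trivial.

Let $\calP$ be the pullback to $B \times C$ of a Poincar\'e bundle on $\Pic^0(C) \times C$. Then $\calO(D_p - D_q) \otimes \calP^{-n}$ is trivial on each fiber of the projection to $B$, so it is the pullback of a line bundle on $B$. After replacing $B$ by a finite cover, that line bundle has an $n^{th}$ root, and twisting $\calP$ by this root gives $\calP^n \cong \calO(D_p - D_q)$. The associated cyclic cover of $B \times C$ is branched along two disjoint sections. It is thus a smooth family over $B$, and its fiber over $(p,q,\calL)$ is $F(p,q,\calL)$.

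The moduli map $B \to M_{2n}$ is constant on the fibers of $B \to T / \tau^*$ by Lemma \ref{lem:Unique}, so it descends to $T / \tau^*$ by Lemma \ref{lem:Descent}. As $\calL$ ranges over $T$, the bundle $\calL^n$ takes infinitely many values, and hence so does the branch locus $\{p,q\}$. If the moduli map were constant, one curve would admit infinitely many nonconstant maps to $C$, contrary to Theorem \ref{thm:dF}.
\end{pf}

The main results now follow.

\begin{pf}[Proof of Theorem \ref{thm:Main}]
Apply Proposition \ref{prop:Odd} when $g$ is odd and Proposition \ref{prop:Even} when $g$ is even. The image is a rational curve by L\"uroth's theorem.
\end{pf}

\begin{pf}[Proof of Corollary \ref{cor:Main}]
By stable reduction, a curve over $\bbC(t)$ has potentially good reduction at every place if and only if its moduli point extends to a morphism $\bbP^1 \to M_g$. For $g = 1, 2$ the target is affine, so the curve is isotrivial. For $g \ge 3$, Theorem \ref{thm:Main} provides a curve over the algebraic closure of $\bbC(t)$ whose moduli point is rational over $\bbC(t)$ and extends to a nonconstant morphism. A curve of genus at least two descends to its field of moduli when the absolute Galois group of that field is projective \cite[\S 4]{DebesEmsalem}, and this holds for $\bbC(t)$.
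\end{pf}

\section{Complete rational surfaces}\label{sec:Surface}

This section proves Theorem \ref{thm:Surface} by iterating a construction of Kodaira \cite{Kodaira} and Parshin \cite{Parshin}. The covers are chosen canonically, so that they respect all automorphisms.

Fix an odd prime $\ell$. Given a smooth projective curve $F$ of genus at least two and a point $x \in F$, let $G$ be the largest quotient of the free group $\pi_1(F \ssm \{x\})$ with exponent $\ell$ and nilpotency class at most two. This is a finite characteristic quotient. A loop around $x$ is a product $\prod [a_j, b_j]$ of commutators of free generators, and it is nontrivial in $G$. Indeed, it survives under the map to the Heisenberg group of order $\ell^3$ that sends $a_1, b_1$ to generators and kills the other $a_j, b_j$.

Let $F[x] \to F$ be the associated Galois cover of smooth projective curves. It is branched exactly over $x$, and it depends only on the isomorphism class of $(F,x)$. Over a small ball, a holomorphic family of pointed curves is topologically trivial, so the curves $F[x]$ form a holomorphic family there.

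\begin{lem}\label{lem:Square}
Let $C$ be a smooth projective curve of genus two. There is an integer $g \ge \ell$ and a morphism $\mu : C \times C \to M_g$ with finite fibers that is invariant under the diagonal action of $\Aut(C)$.
\end{lem}

\begin{pf}
Given $(p,q) \in C \times C$, choose a point $\wt{q} \in C[p]$ above $q$ and define $\mu(p,q)$ to be the isomorphism class of $C[p][\wt{q}\,]$. This is independent of $\wt{q}$, since $C[p] \to C$ is Galois. It is invariant under $\Aut(C)$ since the covers are canonical. Its genus $g$ depends only on $\ell$, and $g \ge \ell$ by the Riemann--Hurwitz formula.

Over a small disk $U \subset C$, the curves $C[p]$ form a family $Y \to U$ with a fiberwise action of $G$, and $Y / G = U \times C$. The map $Y \to M_g$ that sends $\wt{q} \in C[p]$ to $C[p][\wt{q}\,]$ is holomorphic and $G$-invariant. Hence $\mu$ is holomorphic, and so it is a morphism.

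The two maps $C[p][\wt{q}\,] \to C[p] \to C$ determine their branch points $\wt{q}$ and $p$, and hence determine $(p,q)$. By Theorem \ref{thm:dF}, a given curve admits only finitely many such towers up to isomorphism of the middle curve. Thus $\mu$ has finite fibers.
\end{pf}

\begin{pf}[Proof of Theorem \ref{thm:Surface}]
Let $C$ be the curve $y^2 = x^5 + 1$, with $\bbZ / 5$ acting by multiplying $x$ by roots of unity. By Lemma \ref{lem:Square}, the image of $\mu$ is a complete surface in $M_g$ dominated by the diagonal quotient $(C \times C) / (\bbZ / 5)$.

In coordinates $(x_1, y_1, x_2, y_2)$, the function field of this quotient is generated by $y_1$, $y_2$, and $u = x_1 / x_2$. Indeed, these functions are invariant, and $x_2$ has degree at most five over the field they generate. They satisfy
\[
y_1^2 - 1 = u^5 \left(y_2^2 - 1\right)\!,
\]
which is a smooth conic over $\bbC(u)$ with the rational point $(y_1, y_2) = (1,1)$. The quotient is therefore rational, and so is the image of $\mu$ by Castelnuovo's theorem. Letting $\ell$ vary gives infinitely many values of $g$.
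\end{pf}

\begin{thebibliography}{99}

\bibitem{BL}
C.~Birkenhake and H.~Lange.
\newblock \emph{Complex abelian varieties}.
\newblock Springer, second edition, 2004.

\bibitem{BryanDonagi}
J.~Bryan and R.~Donagi.
\newblock Surface bundles over surfaces of small genus.
\newblock \emph{Geom. Topol.}, 6:59--67, 2002.

\bibitem{Catanese}
F.~Catanese.
\newblock Kodaira fibrations and beyond: methods for moduli theory.
\newblock \emph{Jpn. J. Math.}, 12:91--174, 2017.

\bibitem{DebesEmsalem}
P.~D\`ebes and M.~Emsalem.
\newblock On fields of moduli of curves.
\newblock \emph{J. Algebra}, 211:42--56, 1999.

\bibitem{Diaz}
S.~Diaz.
\newblock A bound on the dimensions of complete subvarieties of $\mathcal{M}_g$.
\newblock \emph{Duke Math. J.}, 51:405--408, 1984.

\bibitem{Flapan}
L.~Flapan.
\newblock Monodromy of Kodaira fibrations of genus 3.
\newblock arXiv:1709.03164.

\bibitem{FreyKani}
G.~Frey and E.~Kani.
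\newblock Curves of genus 2 covering elliptic curves and an arithmetical application.
\newblock In \emph{Arithmetic algebraic geometry (Texel, 1989)}, pages 153--176. Birkh\"auser, 1991.

\bibitem{GDH}
G.~Gonz\'alez-D\'iez and W.~J. Harvey.
\newblock On complete curves in moduli space. I, II.
\newblock \emph{Math. Proc. Cambridge Philos. Soc.}, 110:461--466, 467--472, 1991.

\bibitem{GR}
S.~Grushevsky and C.~Ritzenthaler.
\newblock A complete curve of genus 5 in the moduli space of curves of genus 3 and related questions.
\newblock arXiv:2607.13486, 2026.

\bibitem{HarrisMorrison}
J.~Harris and I.~Morrison.
\newblock \emph{Moduli of curves}.
\newblock Springer, 1998.

\bibitem{Igusa}
J.~Igusa.
\newblock Modular forms and projective invariants.
\newblock \emph{Amer. J. Math.}, 89:817--855, 1967.

\bibitem{Kani}
E.~Kani.
\newblock Bounds on the number of non-rational subfields of a function field.
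\newblock \emph{Invent. Math.}, 85:185--198, 1986.

\bibitem{Kodaira}
K.~Kodaira.
\newblock A certain type of irregular algebraic surfaces.
\newblock \emph{J. Analyse Math.}, 19:207--215, 1967.

\bibitem{Moller}
M.~M\"oller.
\newblock Shimura and Teichm\"uller curves.
\newblock \emph{J. Mod. Dyn.}, 5:1--32, 2011.

\bibitem{Moonen}
B.~Moonen.
\newblock Linearity properties of Shimura varieties. I.
\newblock \emph{J. Algebraic Geom.}, 7:539--567, 1998.

\bibitem{Oort}
F.~Oort.
\newblock Complete subvarieties of moduli spaces.
\newblock In \emph{Abelian varieties (Egloffstein, 1993)}, pages 225--235. de Gruyter, 1995.

\bibitem{OortUeno}
F.~Oort and K.~Ueno.
\newblock Principally polarized abelian varieties of dimension two or three are Jacobian varieties.
\newblock \emph{J. Fac. Sci. Univ. Tokyo Sect. IA Math.}, 20:377--381, 1973.

\bibitem{Parshin}
A.~N. Parshin.
\newblock Algebraic curves over function fields. I.
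\newblock \emph{Izv. Akad. Nauk SSSR Ser. Mat.}, 32:1191--1219, 1968.

\bibitem{Takeuchi}
K.~Takeuchi.
\newblock Arithmetic triangle groups.
\newblock \emph{J. Math. Soc. Japan}, 29:91--106, 1977.

\bibitem{Zaal}
C.~Zaal.
\newblock Explicit complete curves in the moduli space of curves of genus three.
\newblock \emph{Geom. Dedicata}, 56:185--196, 1995.

\bibitem{ZaalThesis}
C.~Zaal.
\newblock \emph{Complete subvarieties of moduli spaces of algebraic curves}.
\newblock PhD thesis, Universiteit van Amsterdam, 2005.

\end{thebibliography}

\end{document}
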